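\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[numbers]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\bA}{\bm{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{BELIEF beyond Doubt: A Square-Root Law\\ for Sparse Perfect Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

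\begin{document}
\maketitle

\begin{abstract}
A binary response squares to one, so when it is determined by its predictors, the products of its slopes must cancel exactly. We ask how much dimension reduction this cancellation forces in the binary expansion linear effect (BELIEF) framework. Under perfect separation with $s$ nonzero slopes, we show that the response is a function of $O(\sqrt s)$ interactions of the data bits. The order is sharp. In the language of Boolean functions, Fourier dimension is at most a constant times the square root of Fourier sparsity, which closes the logarithmic gap in Sanyal's theorem. We derive this from a second result: the response is computed by a tree that reads only $O(s^{0.4998})$ interactions along any path. To our knowledge, this is the first improvement on the $O(\sqrt s)$ bound of 2013 for parity decision trees, and it breaks the square-root barrier in the log-rank problem for XOR functions. As a statistical consequence, the distribution-free minimax error for learning such a response from $n$ observations of $p\ge s$ bits is of order $\min(1,p\sqrt s/n)$.
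\end{abstract}

\section{Dimension Reduction Through Certainty}\label{sec:intro}

\subsection{Taking Advantage of an Inherent Rigidity}

Certainty is a strong assumption, and a statistician who makes it is entitled to ask what it buys. This paper studies the question in the BELIEF framework of Brown, Zhang and Meng \cite{belief}, where the currency is dimension.

Let $B$ be a $\pm1$ response, and let $\bA=(A_1,\ldots,A_p)$ be a vector of $\pm1$ predictors taking all $2^p$ values with positive probability. Index the interactions by $x\in\FF_2^p$, and write $\chi_x(\bA)=\prod_{i:x_i=1}A_i$. With no modeling assumption, there are unique slopes $\beta_x$ such that
\begin{equation}\label{eq:belief}
\Eb[B\mid\bA]=\sum_{x\in\FF_2^p}\beta_x\chi_x(\bA).
\end{equation}
Two findings of \cite{belief} are our starting point. First, the interactions with nonzero slopes generate a multiplicative group $G_\cL$, and $B$ is independent of $\bA$ given $G_\cL$. A group of order $2^r$ therefore reduces the predictors to $r$ bits without loss. Second, the slopes remain meaningful under \emph{perfect separation}, that is, when $B=f(\bA)$ for a $\pm1$-valued function $f$. This is the case in which maximum likelihood for a generalized linear model breaks down \cite{albert}. The same article singles out dimension reduction, and sparsity in particular, as a major task left for the framework.

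Suppose, then, that only $s$ slopes besides the intercept are nonzero. In general, sparsity buys no more than it promises. If $\Eb[B\mid\bA]=(A_1+\cdots+A_s)/s$, then $G_\cL$ has $s$ independent generators. Under perfect separation, however, the right side of \eqref{eq:belief} must square to one, and the slopes are tied together by a large system of quadratic equations. We show that $O(\sqrt s)$ bits then suffice, and that this order cannot be improved. If each interaction may be chosen after seeing the previous ones, polynomially fewer suffice. Table~\ref{tab:compare} summarizes the comparison.

\begin{table}[ht]
\caption{Number of interactions needed to determine $\Eb[B\mid\bA]$ in the worst case, when $s$ slopes are nonzero.}
\label{tab:compare}
\begin{center}
\begin{tabular}{l|c|c c}
 & Any response & \multicolumn{2}{c}{Perfect separation}\\
 & & Earlier bound & This article\\ \hline
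Chosen in advance (subgroup) & $s$ & $O(\sqrt s\log s)$ \cite{sanyal} & $\Theta(\sqrt s)$ (Theorem~\ref{thm:group})\\
Chosen sequentially (tree) & $s$ & $O(\sqrt s)$ \cite{twxz} & $O(s^{0.4998})$ (Theorem~\ref{thm:tree})
\end{tabular}
\end{center}
\end{table}

\subsection{Revisiting Sparsity with Four Slopes}\label{sec:example}

A small example shows where the square root comes from. Let $B$ copy $A_2$ when $A_1=1$, and $A_3$ otherwise. Then
\[
B=\tfrac12\,(A_2+A_3+A_1A_2-A_1A_3).
\]
Squaring produces the term $A_2\cdot A_3$, which is canceled by $A_1A_2\cdot A_1A_3$. The four indices sum to zero in $\FF_2^p$, and we call four distinct indices with this property a \emph{parallelogram}. The same must happen in every perfect predictor: any two indices with nonzero slopes belong to a parallelogram of such indices.

More generally, let $k$ address bits select which of $2^k$ further bits is copied to $B$. This \emph{multiplexer} has $s=4^k$ nonzero slopes, each of size $1/\sqrt s$, and its group has $k+\sqrt s$ independent generators. Hence no bound of smaller order than $\sqrt s$ is possible for the subgroup. Yet a tree needs to read only $k+1$ bits.

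The square root has nevertheless been the barrier for trees as well. The standard construction conditions on the interaction with the largest slope. When all slopes have size $1/\sqrt s$, such a step moves the conditional mean by only $1/\sqrt s$, and the analysis gives $\sqrt s$ steps. To do better, we must find a few interactions whose joint effect is much larger than these single steps suggest.

\subsection{Relatives in the Analysis of Boolean Functions}\label{sec:related}

In computer science, the slopes of a perfect predictor are the Fourier coefficients of a Boolean function \cite{odonnell}. The number of nonzero slopes is its Fourier sparsity, and $\log_2|G_\cL|$ is its Fourier dimension \cite{gossw}. Sanyal \cite{sanyal} proved that the dimension is $O(\sqrt s\log s)$, and \cite{cmmmps} refined the bound in terms of other parameters. Whether the logarithm is needed was left open.

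A tree that branches on interactions is called a parity decision tree. Its depth is polynomially equivalent to the communication complexity of the corresponding XOR function \cite{hhl}. The log-rank conjecture \cite{lovaszsaks}, restricted to XOR functions, thus asserts that depth $(\log s)^{O(1)}$ always suffices. Tsang, Wong, Xie and Zhang \cite{twxz} obtained depth $O(\sqrt s)$; see also \cite{stv} for bounds in terms of the $\ell_1$ norm of the slopes. For general matrices, the corresponding square-root bound is due to Lovett \cite{lovett} and, without a logarithmic factor, to Sudakov and Tomon \cite{sudakovtomon}. Mande and Sanyal \cite{mandesanyal} gave another proof of the $O(\sqrt s)$ bound. They also showed that the exponent would improve if many pairs of indices belonged to many parallelograms, but Hatami, Hosseini, Lovett and Ostuni \cite{hhlo} refuted that conjecture. Much stronger bounds are known when the function has small degree over $\FF_2$, most recently from \cite{zhang}.

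Our argument borrows from several sources. The passage from one constant cell to a whole tree is from \cite{twxz}, and the passage to the subgroup is Sanyal's iteration \cite{sanyal}. The proof of Lemma~\ref{lem:light} adapts the Kikuchi graph method \cite{wem} in the form that Alrabiah, Guruswami, Kothari and Manohar \cite{agkm} used for locally decodable codes. Lemma~\ref{lem:super} builds on the classical combination of Riesz products with extremal inequalities for polynomials, as in \cite{dfko}. What we add is a way to discard the parallelograms on which the coding argument fails, by using the signs of the slopes.

Section~\ref{sec:main} states the results on trees, subgroups and prediction. Section~\ref{sec:barrier} presents the dichotomy behind them and its ingredients. Section~\ref{sec:discussion} lists what remains open. All proofs are in the Appendix.

\section{Basic Theory of Sparse Perfect Predictors}\label{sec:main}

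\subsection{Cells and Folding}

We first fix notation. For a function $f$ on $\{-1,1\}^p$, let $\av f$ be its average over the $2^p$ points, and let $\norm f=\av{f^2}^{1/2}$. These averages are a computational device, unrelated to the distribution of $\bA$. We have $f=\sum_x\hat f(x)\chi_x$ with $\hat f(x)=\av{f\chi_x}$, and $\chi_x\chi_y=\chi_{x+y}$. The \emph{spectrum} of $f$ is the set of $x$ with $\hat f(x)\ne0$, and $S(f)$ is the spectrum with $0$ removed. For a set $U\subseteq\FF_2^p$, put
\[
f_U=\sum_{x\in U}\hat f(x)\chi_x .
\]
A \emph{perfect predictor} is a $\pm1$-valued $f$. For $B=f(\bA)$ we have $\beta_x=\hat f(x)$, and $G_\cL$ corresponds to the linear span of $S(f)$.

Let $W$ be a subspace of $\FF_2^p$. A \emph{$W$-cell} is a set on which all $\chi_w$, $w\in W$, take prescribed values. It is specified by $\dim W$ bits and is itself a cube of smaller dimension. The function $f_W$ gives the average of $f$ on each cell. On a cell, interactions whose indices lie in the same coset $C$ of $W$ agree up to sign. They fold into one interaction, whose slope has absolute value $|f_C|$. In particular, a restriction increases neither the number of nonzero slopes nor their $\ell_1$ norm.

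\subsection{Trees and Subgroups}

An \emph{interaction tree} is a binary tree in which each internal node reads one interaction and branches on its sign, and each leaf predicts $1$ or $-1$. Throughout, $C$ denotes an absolute constant when it appears in a bound, and
\[
\tau=\tfrac12-\tfrac1{5000}=0.4998 .
\]

\begin{theorem}\label{thm:tree}
Every perfect predictor $f$ with $|S(f)|\le s$ is computed by an interaction tree of depth at most $Cs^{\tau}$.
\end{theorem}

We have not optimized $\tau$. What matters below is that it is less than $1/2$. Sanyal's iteration sums a series that diverges logarithmically at exponent $1/2$ and converges at any smaller exponent. The small gain for trees therefore yields the exact order for subgroups.

\begin{theorem}\label{thm:group}
For every perfect predictor $f$ with $|S(f)|\le s$, the span of $S(f)$ has dimension at most $C\sqrt s$. Equivalently, $|G_\cL|\le 2^{C\sqrt s}$. For every $s\ge4$, some such predictor has dimension at least $\sqrt s/2$.
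\end{theorem}

Thus nearly all of the $s$ active interactions are products of a few of them. Neither theorem depends on $p$ or on the orders of the interactions. Both also apply when a perfect predictor is observed through independent label flips of constant probability other than $1/2$, since such noise only rescales the slopes.

The two theorems translate directly to communication, by the standard correspondence in \cite{mo,twxz}. Two parties hold $\bm a$ and $\bm a'$ in $\{-1,1\}^p$ and wish to compute $f(\bm a\circ\bm a')$, where $\circ$ is the coordinatewise product.

\begin{corollary}\label{cor:xor}
If the matrix $\{f(\bm a\circ\bm a')\}$ of a perfect predictor has real rank $r$, then its deterministic communication complexity is $O(r^{\tau})$, and its one-way deterministic communication complexity is $O(\sqrt r)$.
\end{corollary}

\subsection{The Sample Size for Learning a Perfect Predictor}

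Naming $s$ interactions among $2^p$ costs about $ps$ bits, so the usual accounting suggests that $ps$ observations are needed. Theorem~\ref{thm:group} says that only $O(\sqrt s)$ of the names are expensive.

Let $\cC(p,s)$ be the class of perfect predictors on $p$ bits with $|S(f)|\le s$. Given i.i.d.\ observations $(\bA_i,f(\bA_i))$, $i\le n$, and an independent copy $\bA$, define
\[
R_n(p,s)=\inf_{\tilde f}\ \sup\ \Pb\{\tilde f(\bA)\ne f(\bA)\}.
\]
The infimum is over all classifiers built from the sample. The supremum is over $f\in\cC(p,s)$ and all distributions of $\bA$.

\begin{theorem}\label{thm:risk}
For $4\le s\le p$ and $n\ge1$, the risk $R_n(p,s)$ is within absolute constant factors of $\min(1,p\sqrt s/n)$. The upper bound is attained by any member of $\cC(p,s)$ that fits the sample.
\end{theorem}

\section{Rethinking the Square-Root Barrier}\label{sec:barrier}

\subsection{A Dichotomy for Indicators}

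Conditioning can make progress in two ways: it can move the mean, or it can fold many slopes together. For $S\subseteq\FF_2^p$, let $|S/W|$ be the number of cosets of $W$ that meet $S$. We call $S$ \emph{$\kappa$-slow} if
\begin{equation}\label{eq:slow}
|S|-|S/W|\le\kappa\dim W\qquad\text{for every subspace }W .
\end{equation}
In words, each bit of conditioning removes at most $\kappa$ slopes by folding. All the results of Section~\ref{sec:main} follow from the next theorem.

\begin{theorem}\label{thm:core}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$ and $J=s^{1/2-1/4000}$. Let $g$ be a $\{0,1\}$-valued function with mean $\mu=\av g\in(0,1/2]$ and $|S(g)|\le s$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $|\hat g(x)|\ge\mu/J$ for some $x\ne0$;
\item[(b)] $S(g)$ is not $(s/J)$-slow.
\end{enumerate}
\end{theorem}

If (a) fails, the standardized slopes are nearly flat, with none much larger than $1/\sqrt s$. If (b) also fails, the spectrum folds at a rate not much larger than $\sqrt s$. The rest of this section explains why an indicator cannot have both properties.

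\subsection{Counting Parallelograms}

For a set $S$, define the \emph{multiplicity} of a direction $t$ and the \emph{energy} of $S$ by
\[
m(t)=|\{x\in S:x+t\in S\}|,\qquad
\cE(S)=\sum_t m(t)^2=\Big\langle\Big(\sum_{x\in S}\chi_x\Big)^4\Big\rangle .
\]
The energy counts the quadruples in $S^4$ that sum to zero. Slow folding limits this count.

\begin{lemma}\label{lem:energy}
Let $S$ be $\kappa$-slow, with $\kappa\ge1$ and $|S|\le\kappa^2$. Then $\cE(X)\le2000\,\kappa^2|X|$ for every $X\subseteq S$.
\end{lemma}

When $\kappa$ is near $\sqrt s$, the lemma still permits about $s^2$ parallelograms, which is just the number that a perfect predictor must have. The next result rules out that many, provided no pair of points is shared by too many of them.

\begin{lemma}\label{lem:light}
Let $S$ be $\kappa$-slow with $|S|\le s$, and let $\cP$ be a nonempty family of parallelograms in $S$. Suppose that every point covered by $\cP$ lies in at least $d$ members, where $d$ is a positive integer, and that any two points lie together in at most $K$ members. If $0<q\le1/100$ and $K\le\min(dq,\,d^2q^3)$, then $\kappa q\log_2s\ge10^{-4}$.
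\end{lemma}

With $d\approx s$ and $q$ slightly below $1/\sqrt s$, the lemma applies as soon as $K$ is somewhat smaller than $\sqrt s$. The obstruction therefore comes from directions whose multiplicity is near $\sqrt s$.

\begin{remark}\label{rem:grid}
This obstruction is real. Take linearly independent $u_1,\ldots,u_k,v_1,\ldots,v_k$, and consider the $s=k^2$ points $u_i+v_j$. Every pair of them lies in a parallelogram, yet the set is $\sqrt s$-slow. No argument that uses only the existence of parallelograms can prove Theorem~\ref{thm:core}.
\end{remark}

\subsection{Putting the Signs to Work}

A standardized indicator $F$ satisfies $F^2=1+bF$ for a constant $b$. The following identity uses this equation to remove a prescribed set of directions around a point $x$.

\begin{lemma}\label{lem:cubic}
Let $\av F=0$ and $F^2=1+bF$, and let $x\ne0$ and $h=\chi_xF$. Suppose that $U$ contains $0$ and every $t\in S(F)$ with $x+t\in S(F)$. Then $H=h_U$ satisfies
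\begin{equation}\label{eq:cubic}
\av{(h-H)^3}=-2(1+b^2)\hat F(x)+3\av{H^2h}-\av{H^3}.
\end{equation}
\end{lemma}

The left side of \eqref{eq:cubic} is a sum over the parallelograms through $x$ that use no direction from $U$. We will let $U$ contain the directions of large multiplicity. Parallelograms with exactly one such direction, which counting cannot exclude, have disappeared from the right side. If the last two terms are negligible, then many parallelograms remain on the left, and Lemma~\ref{lem:light} gives a contradiction.

The last two terms are small because a bounded function with few slopes cannot accumulate many separate effects.

\begin{lemma}\label{lem:super}
Let $|F|\le M$ and $\sum_x|\hat F(x)|\le2^kM$, where $k\ge1$ is an integer. Let $W_0\subseteq W_1\subseteq\cdots\subseteq W_r$ be subspaces. For $1\le i\le r$, let $G_i$ be a real function with $\norm{G_i}=1$, whose spectrum lies in $W_i$ and contains no two points congruent modulo $W_{i-1}$. Then
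\[
\sum_{i=1}^r\big|\av{(G_i^2-1)F}\big|\le16k^2M .
\]
\end{lemma}

Each $G_i^2$ reweights the cube, and $\av{(G_i^2-1)F}$ is the resulting shift in the mean of $F$. The total shift is only polylogarithmic in the sparsity. The lemma does not require the spectra of different $G_i$ to span independent subspaces. This lets us absorb all large shifts into one small subspace, which by \eqref{eq:slow} affects few slopes.

\section{Further Explorations}\label{sec:discussion}

Theorem~\ref{thm:group} settles the order of the sufficient subgroup under perfect separation. Theorem~\ref{thm:tree} does not settle the depth of the tree. The conjectured answer is polylogarithmic, and our exponent is far from it. Our proof uses only parallelograms and treats only nearly flat slopes. Longer relations have led to polylogarithmic dimension bounds for locally correctable codes \cite{km,ag}, and a signed version of those arguments seems a natural next step.

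Two statistical questions also remain. Theorem~\ref{thm:risk} concerns sample size, and we offer no efficient algorithm for finding the subgroup from data. In addition, the equation $F^2=1+bF$ is used exactly. It would be useful to know how much of the square-root reduction survives when the response is only nearly determined by its predictors.

\appendix
\section{Proofs}

\subsection{Standard Facts}

We use Markov's inequality for polynomials \cite{be}: if a real polynomial of degree at most $k$ is bounded in absolute value by $M$ on an interval of length $L$, then its derivative is bounded there by $2k^2M/L$. We also use the following four facts.

\medskip\noindent\textbf{Uncertainty} \cite{ds}. \emph{A nonzero function $P$ whose spectrum has at most $k$ points is nonzero on at least a fraction $1/k$ of the cube.} Indeed, $\max P^2\le k\av{P^2}$ by the Cauchy--Schwarz inequality.

\medskip\noindent\textbf{Halving} \cite{twxz}. \emph{If $f$ is constant on some $W$-cell, then every coset $C\ne W$ that meets $S(f)$ meets it at least twice.} Otherwise $|f_C|$ would be a positive constant, and the restriction to that cell would have a nonzero slope.

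\medskip\noindent\textbf{Saturation.} \emph{Given a set $U$, a subspace $V$ and an integer $R\ge1$, there is a subspace $W\supseteq V$ with $\dim W\le\dim V+|U|/R$ such that $U\setminus W$ is a union of at most $R$ sets, each linearly independent modulo $W$.}

To see this, choose $W\supseteq V$ to maximize $|U\cap W|-R\dim W$. Comparison with $V$ gives the dimension bound. Comparison with $W+\operatorname{span}Y$ shows that every $Y\subseteq U\setminus W$ has size at most $R$ times its rank modulo $W$. The covering theorem of Horn and Edmonds \cite{horn,edmonds} states that a finite family of vectors in which every subfamily has size at most $R$ times its rank is a union of $R$ independent families.

\medskip\noindent\textbf{Matchings} \cite{gkst}. \emph{Let $\phi$ map a nonempty finite set $\Omega$ into a finite vector space over $\FF_2$, and let $I$ be a linearly independent set in that space. For each $i\in I$, let $M_i$ be a matching on $\Omega$ whose edges $\{\omega,\omega'\}$ satisfy $\phi(\omega)+\phi(\omega')=i$. Then}
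\begin{equation}\label{eq:match}
\sum_{i\in I}2|M_i|\le|\Omega|\log_2|\Omega| .
\end{equation}
For the proof, take $\omega$ uniform and write $\phi(\omega)$ in a basis extending $I$. Given the edge of $M_i$ containing $\omega$, the $i$th coordinate is a fair bit and the other coordinates are fixed. Hence the entropy of the $i$th coordinate given the others is at least $2|M_i|/|\Omega|$. These conditional entropies sum to at most the entropy of $\phi(\omega)$, which is at most $\log_2|\Omega|$.

\medskip
Finally, we record some immediate consequences of \eqref{eq:slow}. If $S$ is $\kappa$-slow, then so is every subset of $S$, and:
\begin{enumerate}
\item[(S1)] $m(t)\le2\kappa$ for every $t\ne0$;
\item[(S2)] a coset of $W$ contains at most $\kappa\dim W+1$ points of $S$;
\item[(S3)] at most $2\kappa\dim W$ points of $S$ share their coset of $W$ with another point of $S$.
\end{enumerate}

\subsection{Proofs for Section~\ref{sec:main}}

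Here we assume Theorem~\ref{thm:core}, which is proved in Appendix~\ref{app:core}.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We first show that, for an absolute constant $C_1$,
\begin{equation}\label{eq:cert}
\text{$f$ is constant on a $W$-cell for some $W$ with }\dim W\le C_1s^{\tau}.
\end{equation}
For $s<s_0$, take the span of $S(f)$. For $s\ge s_0$, let $g$ be the indicator of the less frequent value of $f$. Keep $s$ and $J$ fixed. As long as $g$ is not identically zero on the current cell, apply Theorem~\ref{thm:core} to its restriction, whose mean we denote by $\mu$.

In case (a), condition on $\chi_x$ and keep the half on which the mean is $\mu-|\hat g(x)|\le\mu(1-1/J)$. In case (b), take a subspace $W$ violating \eqref{eq:slow} and keep a $W$-cell on which the mean is at most $\mu$. Then $|S(g)|$ decreases by more than $(s/J)\dim W$.

Neither $\mu$ nor $|S(g)|$ ever increases. The steps of type (b) therefore use at most $J$ bits in total. By uncertainty, $\mu$ is either zero or at least $1/(s+1)$, so there are at most $J\log(s+1)+1$ steps of type (a). Since $J\log s=O(s^\tau)$, this proves \eqref{eq:cert}.

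Now read a basis of the subspace in \eqref{eq:cert}. By halving, the restriction of $f$ to \emph{every} $W$-cell has at most $s/2$ nonzero slopes besides the intercept. Repeating the construction in each cell gives depth at most $C_1\sum_{i\ge0}(s/2^i)^\tau=O(s^\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
We enlarge a subspace $W$, starting from $\{0\}$. Let $\ell$ be the number of cosets $C\ne W$ that meet $S(f)$, and suppose $\ell\ge1$. By uncertainty and the Cauchy--Schwarz inequality, the average over $W$-cells of the number of these cosets with $f_C\ne0$ is at least
\[
\sum_C\frac1{|C\cap S(f)|}\ge\frac{\ell^2}{s}.
\]
Thus the restriction of $f$ to some cell has $t\ge\max(1,\ell^2/s)$ nonzero slopes besides the intercept. Applying \eqref{eq:cert} and halving to this restriction gives $W'\supseteq W$ with $\dim W'-\dim W\le C_1t^\tau$, such that those $t$ cosets occupy at most $t/2$ cosets of $W'$ other than $W'$ itself.

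Replacing $W$ by $W'$ lowers $\ell$ by at least $t/2$. The cost in dimension per unit decrease of $\ell$ is at most $2C_1\psi(\ell)$, where $\psi(y)=\min\{1,(s/y^2)^{1-\tau}\}$ is nonincreasing. When $\ell$ reaches zero, we have $S(f)\subseteq W$ and
\[
\dim W\le2C_1\sum_{\ell\ge1}\psi(\ell)\le2C_1\int_0^\infty\psi(y)\,dy=2C_1\Big(1+\frac1{1-2\tau}\Big)\sqrt s .
\]
The multiplexer with $k=\lfloor\log_4s\rfloor$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xor}]
The $\chi_x$ are eigenvectors of the matrix, with eigenvalues $2^p\hat f(x)$, so $|S(f)|\le r$. Since $\chi_x(\bm a\circ\bm a')=\chi_x(\bm a)\chi_x(\bm a')$, each node of a tree is simulated by exchanging two bits. For the one-way bound, the first party sends $\chi_x(\bm a)$ for $x$ in a basis of the span of $S(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:risk}]
Let $r=\lceil C\sqrt s\rceil$, with $C$ from Theorem~\ref{thm:group}. A member of $\cC(p,s)$ is specified by $r$ vectors spanning its spectrum, together with the locations in their span and the values of $s+1$ coefficients. Each value is a multiple of $2^{-r}$ in $[-1,1]$. Hence
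\[
\log_2|\cC(p,s)|\le pr+(s+1)(2r+2)=O(p\sqrt s).
\]
The probability that some member with error above $\epsilon$ fits the sample is at most $|\cC(p,s)|e^{-n\epsilon}$. Integrating over $\epsilon$ bounds the risk by $\{1+\log|\cC(p,s)|\}/n$.

For the lower bound, let $k=\lfloor\log_4s\rfloor$. For each value of the first $k$ bits, let $f$ be an arbitrary interaction of the remaining bits. Such an $f$ has at most $4^k\le s$ nonzero coefficients. These functions realize every labeling of the $V=2^k(p-k)\ge p\sqrt s/4$ points at which exactly one of the remaining bits is $-1$. Give $V-1$ of these points probability $w=\min\{1/V,1/(2n)\}$ each, put the remaining mass on the last one, and choose the labels uniformly at random. Each of the $V-1$ points is absent from the sample with probability at least $1/2$, and is then misclassified with probability $1/2$. The risk is at least $(V-1)w/4$.
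\end{proof}

\subsection{Proofs of the Lemmas in Section~\ref{sec:barrier}}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
At most $3|X|^2\le3\kappa^2|X|$ quadruples with sum zero have a repeated entry, and each parallelogram accounts for $24$ quadruples. It suffices to show that $X$ contains at most $81\kappa^2|X|$ parallelograms.

Suppose not. Repeatedly deleting points that lie in at most $81\kappa^2$ parallelograms leaves a nonempty set $X'$, in which every point lies in more than $81\kappa^2$ parallelograms. Form $Z$ by keeping each point of $X'$ independently with probability $q=1/(9\kappa)$, and let $W=\operatorname{span}Z$.

Fix $x\in X'$. From each parallelogram of $X'$ through $x$, choose two of the other three points. The chosen pairs are distinct. They form a graph with $e>81\kappa^2$ edges, whose degrees are at most $\kappa$ by (S1). Let $Y$ count the edges contained in $Z$. Then $\Eb Y=eq^2>1$, and
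\[
\Eb Y^2\le eq^2+2e\kappa q^3+e^2q^4\le4(\Eb Y)^2 .
\]
Therefore $\Pb(Y>0)\ge1/4$. If $Y>0$, then $x$ is congruent modulo $W$ to the fourth point of a parallelogram. Taking expectations in (S3) gives $|X'|/4\le2\kappa q|X'|=2|X'|/9$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
Let $X$ be the set of covered points and $n=|X|$. Counting the members through one point gives $n\ge3d/K\ge3/q\ge300$. Put $\ell=\lceil qn\rceil$ and $\rho=\ell/n$. Then $q\le\rho\le2q$, and so
\begin{equation}\label{eq:K}
K\le d\rho,\qquad K\le d^2\rho^3 .
\end{equation}
Form $Z$ by keeping each point of $X$ independently with probability $\rho$, and let $W=\operatorname{span}Z$. Let $\Omega=X^\ell\times X^\ell$, and let $\phi(\omega)$ be the sum of the $2\ell$ entries of $\omega$, taken modulo $W$.

\emph{A graph for each point.} For every $x\in X$, choose exactly $d$ members of $\cP$ through $x$, and order the other three points of each. This gives a set $\cT_x$ of $d$ triples. Fix $i\in X$. A \emph{chain} is a pair of triples
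\[
(y,u,v)\in\cT_i,\qquad(z,u',v')\in\cT_y .
\]
There are $d^2$ chains, and each satisfies $i+z=u+v+u'+v'$.

A \emph{potential edge} consists of a chain, one position in each of the two blocks of $\Omega$, and values for the other $2\ell-2$ entries. It joins the element having $(u,u')$ in those positions to the element having $(v,v')$ there. It is \emph{present} if $z\in Z$, in which case $\phi$ changes by $i$ along it. There are $d^2\rho^2|\Omega|$ potential edges, and each is present with probability $\rho$.

\emph{Degrees.} Fix a chain and two positions. Choose the other entries uniformly, and condition on $z\in Z$. Let $D$ be the number of present edges that share an endpoint with the resulting edge, including that edge itself. Let $(w,w')$ stand for $(u,u')$ or $(v,v')$, according to the endpoint considered. For a second chain, with entries marked by a subscript $2$, let $(w_2,w_2')$ stand for $(u_2,u_2')$ or $(v_2,v_2')$. For each of these four choices, the contribution to $\Eb D$ is at most
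\[
\sum_{\text{second chains}}(\rho+1\{w_2=w\})(\rho+1\{z_2=z\})(\rho+1\{w_2'=w'\}).
\]
We count the chains in which some of $w_2,z_2,w_2'$ are prescribed.
\begin{itemize}
\item If one is prescribed, there are at most $K$ choices for the triple containing it, and hence at most $Kd$ chains.
\item If $w_2$ and one other are prescribed, there are at most $K^2$ chains.
\item If $z_2$ and $w_2'$ are prescribed, there are at most $K$ choices for the second parallelogram, two for $y_2$ within it, and $K$ for the first triple. This gives at most $2K^2$ chains.
\item If all three are prescribed, there are at most $K$ first triples, and each determines the second.
\end{itemize}
By \eqref{eq:K},
\[
\Eb D\le4\,(d^2\rho^3+3Kd\rho^2+4K^2\rho+K)\le36\,d^2\rho^3 .
\]

\emph{Matchings.} Order the present edges at random, and keep those that precede all other present edges meeting them. An edge is kept with probability $1/D$, and the kept edges form a matching. By Jensen's inequality, a maximum matching $M_i$ of present edges satisfies
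\[
\Eb|M_i|\ge\frac{d^2\rho^3|\Omega|}{36\,d^2\rho^3}=\frac{|\Omega|}{36}.
\]
Call $i$ \emph{good} if $|M_i|\ge|\Omega|/72$. Since $|M_i|\le|\Omega|/2$, each $i$ is good with probability at least $1/36$.

By \eqref{eq:match}, a set of good points that is independent modulo $W$ has size at most $72\ell\log_2n$. All good points therefore lie in a subspace of dimension at most $|Z|+72\ell\log_2n$. Applying (S2) and taking expectations, we obtain
\[
n/36\le73\,\kappa\rho n\log_2n+1 .
\]
As $300\le n\le s$ and $\rho\le2q$, this gives $\kappa q\log_2s\ge(1/36-1/300)/146>10^{-4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cubic}]
Since $F^3=b+(1+b^2)F$, we have $\av{h^3}=\av{\chi_xF^3}=(1+b^2)\hat F(x)$. The assumption on $U$ gives $\av H=\hat F(x)$ and
\[
\av{HF}=\sum_t\hat F(x+t)\hat F(t)=\av{\chi_xF^2}=b\hat F(x).
\]
Because $h^2=1+bF$, it follows that $\av{Hh^2}=(1+b^2)\hat F(x)$. Now expand $(h-H)^3$.
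\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:super}]
Put $\nu_i=G_i^2-1$. Its spectrum lies in $W_i\setminus W_{i-1}$. Fix a coset $C$ of $W_{i-1}$. For each $t$ in the spectrum of $G_i$, at most one $t'$ in that spectrum has $t+t'\in C$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:coset}
\sum_{v\in C}|\hat\nu_i(v)|\le\sum_{t+t'\in C}|\hat G_i(t)\hat G_i(t')|\le1 .
\end{equation}
For complex $\zeta$ with $|\zeta|\le1$, let $\Pi_i=\prod_{l\le i}(1+\zeta\nu_l)$, with $\Pi_0=1$. We claim that $\Pi_i$ has mean one, has spectrum in $W_i$, and has all coefficients of modulus at most one. Indeed, in
\[
\Pi_i=\Pi_{i-1}+\zeta\nu_i\Pi_{i-1},
\]
the first term has spectrum in $W_{i-1}$ and the second in $W_i\setminus W_{i-1}$. The coefficients of the second term have modulus at most one by \eqref{eq:coset}. The claim follows by induction.

Consider the real polynomial $P(\zeta)=\av{F\,\Pi_r}$. By the claim, $|P|\le2^kM$ on the unit disc, so every coefficient of $P$ is at most $2^kM$ in absolute value. For $\zeta\in[0,1]$, the function $\Pi_r$ is nonnegative with mean one, so $|P(\zeta)|\le M$. The terms of $P$ of degree above $k$ contribute at most $M$ on $[0,1/2]$. Thus the truncation of $P$ at degree $k$ is bounded by $2M$ there. Markov's inequality gives
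\[
\Big|\sum_i\av{\nu_iF}\Big|=|P'(0)|\le8k^2M .
\]
The hypotheses pass to subsequences. Applying this bound separately to the positive and the negative terms completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}}\label{app:core}

Suppose that (a) and (b) both fail. Throughout, $s$ is sufficiently large, and all implied constants are absolute. Put
\[
N=s^{1/4000},\qquad\kappa=s/J=N\sqrt s,\qquad\lambda=1/J=N/\sqrt s .
\]
Then $S=S(g)$ is $\kappa$-slow, and $m(t)$ refers to this set. Let $\sigma^2=\mu(1-\mu)\ge\mu/2$, and set $F=(g-\mu)/\sigma$ and $a_x=\hat F(x)$. We have $\av F=0$ and $F^2=1+bF$ with $b=(1-2\mu)/\sigma$. Since (a) fails, $|a_x|\le\sqrt{2\mu}/J$. Parseval's identity then gives $1\le2\mu N^2$, and so $\sigma\ge1/(2N)$. In summary,
\begin{equation}\label{eq:basic}
\sum_xa_x^2=1,\qquad|a_x|\le\lambda,\qquad\sum_x|a_x|\le\sqrt s,\qquad|F|\le2N .
\end{equation}

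\medskip\noindent\textbf{Step 1: Light parallelograms have little weight.}
Let $K=N^{-14}\sqrt s$. Call a parallelogram in $S$ \emph{light} if the sum $t$ of any two of its points has $m(t)\le K$. Its \emph{weight} is the product of the four values $|a_x|$. We claim that
\begin{equation}\label{eq:weight}
\text{the light parallelograms have total weight at most }1/N .
\end{equation}
Starting from the family of all light parallelograms, repeatedly choose a covered point that lies in fewer than $d=\lceil s/N^4\rceil$ remaining members, and delete those members. The total weight deleted is at most $(s/N^4)\lambda^3\sum_x|a_x|\le1/N$.

If any members remained, Lemma~\ref{lem:light} would apply to them with $q=N^{-2}s^{-1/2}$, because $dq\ge N^{-6}\sqrt s$ and $d^2q^3\ge K$. It would give $(\log_2s)/N\ge10^{-4}$, which is false for large $s$. This proves \eqref{eq:weight}.

\medskip\noindent\textbf{Step 2: Two consequences of Lemma~\ref{lem:super}.}
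By \eqref{eq:basic}, the lemma applies with $M=2N$ and $k=\lceil\log_2s\rceil$ to $F$, to every $h=\chi_xF$, and to their restrictions to cells. The resulting bound $16k^2M$ is at most $N^2$.

First, let $I=\{t_1,t_2,\ldots\}$ be independent modulo a subspace $W$. On each $W$-cell, apply the lemma to $h$ with $G_i=(1+\chi_{t_i})/\sqrt2$, for which $G_i^2-1=\chi_{t_i}$. A function $G$ with spectrum in $W$ is constant on each cell. Multiplying by $|G|$ and averaging over cells gives
\begin{equation}\label{eq:level}
\sum_{t\in I}|\av{G\chi_th}|\le N^2\norm G .
\end{equation}

Second, put $j=\lfloor N^{-560}\sqrt s\rfloor$ and $\Lambda=N^{-61}$. We construct a subspace $W^*$ such that
\begin{equation}\label{eq:nospike}
|\av{G^2F}|\le\Lambda\norm G^2
\end{equation}
whenever the spectrum of $G$ spans at most $2j+1$ dimensions and has no two points congruent modulo $W^*$. Start from $\{0\}$. As long as some such $G$ violates \eqref{eq:nospike} for the current subspace, add the span of its spectrum. Since $\av F=0$, Lemma~\ref{lem:super} allows at most $N^2/\Lambda$ additions. Hence $\dim W^*\le3N^{-497}\sqrt s$.

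Let $\cM$ be the set of points of $S$ that are congruent modulo $W^*$ to another point of $S$. By (S3),
\begin{equation}\label{eq:merged}
|\cM|\le6N^{-496}s .
\end{equation}

We also need \eqref{eq:nospike} with $F$ replaced by $h=\chi_xF$. Suppose that the spectrum of $G$ spans at most $2j$ dimensions and has no two points congruent modulo $W^*$. Color the cosets of $W^*$ red or blue by independent fair coins. Let $G_1$ be the part of $G$ on red cosets, and let $G_2$ be the part of $\chi_xG$ on blue cosets. Both $G_1+G_2$ and $G_1-G_2$ are covered by \eqref{eq:nospike}, so
\[
4|\av{G_1G_2F}|\le2\Lambda(\norm{G_1}^2+\norm{G_2}^2).
\]
Averaging over colorings shows that, in the expansion
\[
\av{G^2h}=\sum_{t,t'}\hat G(t)\hat G(t')\,a_{x+t+t'},
\]
the terms with $x+t+t'\notin W^*$ have a sum of absolute value at most $2\Lambda\norm G^2$. Among the other terms, each $t$ and each $t'$ occurs at most once, so they contribute at most $\lambda\norm G^2$. As $\lambda\le\Lambda$, we conclude that
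\begin{equation}\label{eq:twist}
|\av{G^2h}|\le3\Lambda\norm G^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: Typical points.}
Let $K'=N^{-51}\sqrt s$. For $x\in S$, define
\[
T_x=\{t:\ x+t\in S,\ \text{and either }t\in S\cup\{0\}\text{ or }m(t)>K\}.
\]
Define $T_x'\supseteq T_x$ in the same way with $K'$ in place of $K$. Let $T_x''$ be the set of $t\in T_x'$ with $x+t\in\cM$. By (S1) and Lemma~\ref{lem:energy},
\[
\sum_{x\in S}|T_x|\le s+2\kappa s+\frac{\cE(S)}K=O(N^{16}s^{3/2}),
\]
and likewise $\sum_x|T_x'|=O(N^{53}s^{3/2})$. H\"older's inequality, Lemma~\ref{lem:energy} and \eqref{eq:merged} give
\[
\sum_{y\in\cM}\sum_{x\in S}m(x+y)=\Big\langle\Big(\sum_{y\in\cM}\chi_y\Big)\Big(\sum_{x\in S}\chi_x\Big)^3\Big\rangle
\le\cE(\cM)^{1/4}\cE(S)^{3/4}=O(N^{-122}s^2).
\]
For each $y\in\cM$, exactly $m(y)\le2\kappa$ points $x\in S$ have $x+y\in S$. Therefore
\[
\sum_{x\in S}|T_x''|\le(1+2\kappa)|\cM|+O(N^{-122}s^2)/K'=O(N^{-71}s^{3/2}).
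\]
Call $x\in S$ \emph{typical} if
\begin{equation}\label{eq:typical}
|a_x|\ge\frac1{2\sqrt s},\qquad|T_x|\le N^{20}\sqrt s,\qquad|T_x'|\le N^{57}\sqrt s,\qquad|T_x''|\le N^{-67}\sqrt s .
\end{equation}
The points failing the first condition contribute at most $1/4$ to $\sum_xa_x^2$. Each of the other conditions fails for $O(s/N^4)$ points, which contribute $O(N^{-2})$. Hence
\begin{equation}\label{eq:mass}
\sum_{x\text{ typical}}a_x^2\ge\frac12 .
\end{equation}
In Steps 4--6 we fix a typical $x$, write $h=\chi_xF$, and drop the subscript from $T_x,T_x',T_x''$. Note that $\hat h(t)=a_{x+t}$.

\medskip\noindent\textbf{Step 4: Pieces of low dimension.}
Let $U_1,U_2,\ldots$ be disjoint subsets of $T'$, each spanning at most $2j$ dimensions. We claim that
\begin{equation}\label{eq:pieces}
\sum_k|\av{h_{U_k}^2h}|\le7N^{-2}s^{-1/2}.
\end{equation}
No two points of $U_k\setminus T''$ are congruent modulo $W^*$, so \eqref{eq:twist} applies to $G=h_{U_k\setminus T''}$. Moreover, $h_{U_k}^2-G^2=h_{U_k\cap T''}(h_{U_k}+G)$ and $|h|\le2N$. Thus
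\[
|\av{h_{U_k}^2h}|\le3\Lambda\norm{h_{U_k}}^2+4N\norm{h_{U_k\cap T''}}\,\norm{h_{U_k}} .
\]
By the Cauchy--Schwarz inequality, the sum over $k$ is at most $3\Lambda\lambda^2|T'|+4N\lambda^2\sqrt{|T''|\,|T'|}$. Now \eqref{eq:typical} gives \eqref{eq:pieces}.

\medskip\noindent\textbf{Step 5: The choice of $H$, and the term $\av{H^3}$.}
Apply saturation to $T$, with $V=\{0\}$ and $R_1=\lceil N^{-25}\sqrt s\rceil$. This gives a subspace $W$ with $\dim W\le N^{45}$, such that $T\setminus W$ is a union of at most $R_1$ independent sets. Define
\[
U=(T'\cap W)\cup(T\setminus W),\qquad P=h_{T'\cap W},\qquad Q=h_{T\setminus W},\qquad H=h_U=P+Q .
\]
Then $T\subseteq U\subseteq T'$. Since $P^2$ has spectrum in $W$ and $Q$ has none there, $\av{P^2Q}=0$. Hence
\begin{equation}\label{eq:three}
\av{H^3}=\av{Q^3}+\av{h_W(P^2+3Q^2)}-\av{(h_W-P)(P^2+3Q^2)}.
\end{equation}
We bound the three terms in turn.

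For the first, if $T\setminus W$ is nonempty, apply \eqref{eq:match} with $\Omega=T\setminus W$, the identity map $\phi$, and each of the independent sets. The matching for $t$ consists of all pairs $\{u,u+t\}\subseteq\Omega$. We find that $\Omega$ contains at most $R_1|T|\log_2s$ ordered triples with sum zero. Thus
\[
|\av{Q^3}|\le\lambda^3R_1|T|\log_2s\le2N^{-2}s^{-1/2}\log_2s .
\]

For the second, $\av{h_WP^2}=\av{hP^2}$. The part of $Q^2$ with spectrum in $W$ is $\sum_{C\ne W}h_{T\cap C}^2$, where $C$ ranges over cosets of $W$. Therefore $\av{h_WQ^2}=\sum_{C\ne W}\av{h_{T\cap C}^2h}$. The sets $T'\cap W$ and $T\cap C$ are disjoint subsets of $T'$, and each spans at most $N^{45}+1\le2j$ dimensions. By \eqref{eq:pieces}, the second term is at most $21N^{-2}s^{-1/2}$ in absolute value.

For the third, every $u$ in the spectrum of $h_W-P$ satisfies $x+u\in S\cap(x+W)$ and $u\notin T'$. By (S2), there are at most $2N^{46}\sqrt s$ such $u$. Each has $m(u)\le K'$, so the coefficients of $P^2$ and $Q^2$ at $u$ are at most $\lambda^2K'$ in absolute value. The third term is therefore at most
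\[
4\lambda^3K'\cdot2N^{46}\sqrt s=8N^{-2}s^{-1/2}
\]
in absolute value. Altogether, uniformly over typical $x$,
\begin{equation}\label{eq:H3}
\av{H^3}=o(s^{-1/2}).
\end{equation}

\medskip\noindent\textbf{Step 6: The term $\av{H^2h}$.}
Let $R=\lceil N^{57}\sqrt s/j\rceil=O(N^{617})$, so that $|U|\le Rj$. We partition $U$ in stages. At stage $k$, choose $j$ of the remaining elements, or all of them if fewer remain, and let $V$ be their span. Apply saturation to the remaining set, with this $V$ and $R$. We obtain a subspace $V_k\supseteq V$ with $\dim V_k\le2j$. Remove the set $U_k$ of remaining elements that lie in $V_k$. What is left, denoted by $U_{>k}$, is a union of at most $R$ sets independent modulo $V_k$. The process ends within $R$ stages, and
\[
\av{H^2h}=\sum_k\av{h_{U_k}^2h}+2\sum_k\av{h_{U_k}h_{U_{>k}}h}.
\]
The first sum is bounded by \eqref{eq:pieces}. For the second, $h_{U_k}$ has spectrum in $V_k$, so \eqref{eq:level} gives
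\[
|\av{h_{U_k}h_{U_{>k}}h}|\le\lambda\sum_{t\in U_{>k}}|\av{h_{U_k}\chi_th}|\le\lambda RN^2\norm{h_{U_k}} .
\]
Also, $\sum_k\norm{h_{U_k}}\le\sqrt R\,\norm H\le\lambda\sqrt{R|T'|}$. The second sum is thus at most
\[
\lambda^2N^2R^{3/2}|T'|^{1/2}=O(N^{958}s^{-3/4})=O(N^{-42}s^{-1/2})
\]
in absolute value, because $s^{1/4}=N^{1000}$. Uniformly over typical $x$, we obtain
\begin{equation}\label{eq:H2}
\av{H^2h}=o(s^{-1/2}).
\end{equation}

\medskip\noindent\textbf{Step 7: The contradiction.}
For each typical $x$, let $L_x=h-H$. Since $U\supseteq T$, Lemma~\ref{lem:cubic} applies. Together with \eqref{eq:H3}, \eqref{eq:H2} and $|a_x|\ge1/(2\sqrt s)$, it yields
\[
|\av{L_x^3}|\ge2|a_x|-o(s^{-1/2})\ge|a_x| .
\]
On the other hand, every $t$ in the spectrum of $L_x$ is nonzero and has $m(t)\le K$. Each nonzero term of
\[
\av{L_x^3}=\sum_{t,u}\hat L_x(t)\hat L_x(u)\hat L_x(t+u)
\]
therefore comes from a light parallelogram $\{x,\,x+t,\,x+u,\,x+t+u\}$. A parallelogram occurs at most six times for each of its four points. By \eqref{eq:mass} and \eqref{eq:weight},
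\[
\frac12\le\sum_{x\text{ typical}}a_x^2\le\sum_{x\text{ typical}}|a_x|\,|\av{L_x^3}|\le\frac{24}N .
\]
This is impossible for large $s$, and the theorem follows. \qed

\end{document}
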